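\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\d}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\PN}{\mathcal P_N}
\newcommand{\dm}{\d_{\mathcal M}}
\newcommand{\asdim}{\operatorname{asdim}}

\begin{document}

\title{Acylindrical actions on quasi-trees\\ that retain every loxodromic element}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every acylindrical action on a hyperbolic space can be replaced by a cobounded acylindrical action on a quasi-tree with exactly the same loxodromic elements. For an infinite hyperbolic group $G$, we construct $\dim\partial G+1$ such actions whose product gives a quasi-isometric embedding of $G$. This number of factors is optimal. The proofs use a game played along paths in place of projection complexes. As an application, every hyperbolic group, residually finite or not, has property (QT) and admits globally stable cylinders.
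\end{abstract}

\section{Introduction}

An isometric action of a group $G$ on a metric space $(S,\d)$ is called \emph{acylindrical} if each $\e>0$ admits constants $R,B$ with the following property: whenever $\d(x,y)\ge R$, no more than $B$ elements of $G$ move both $x$ and $y$ by at most $\e$. An element $g$ is \emph{loxodromic} if $\lim \d(x,g^nx)/n>0$. A \emph{quasi-tree} is a connected graph quasi-isometric to a tree.

Balasubramanya \cite{Bal} proved that a group with a non-elementary acylindrical action on a hyperbolic space also has a non-elementary cobounded acylindrical action on a quasi-tree. A second proof was given by Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}. Both proofs use the projection complexes of \cite{BBF}. Such a complex only detects geodesics having large projections to a chosen family of cosets or axes, so most of the original action may be lost. This leads to the following.

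\begin{prob}\label{q}
How much of a given acylindrical action can be retained by acylindrical actions on quasi-trees?
\end{prob}

One cannot retain the metric, since a one-ended hyperbolic group does not embed quasi-isometrically in a tree. Our main result says that one can retain all the loxodromic elements at once.

\begin{thm}\label{main}
Let a group $G$ act acylindrically on a hyperbolic space $S$, and let $o\in S$. Then $G$ has a generating set $Y$ such that:
\begin{itemize}
\item[(a)] the Cayley graph $\Gamma(G,Y)$ is a quasi-tree, and the action of $G$ on it is acylindrical;
\item[(b)] an element of $G$ is loxodromic on $\Gamma(G,Y)$ if and only if it is loxodromic on $S$;
\item[(c)] $|g|_Y\le \d(o,go)+1$ for all $g\in G$.
\end{itemize}
\end{thm}

The group need not be countable, and the given action need not be cobounded. If the given action is non-elementary, then so is the new one, by (b) and \cite[Theorem 1.1]{Osi}. Thus Theorem \ref{main} contains \cite[Theorem 1.2]{Bal}. An acylindrical action on a hyperbolic space is \emph{universal} if its loxodromic elements include those of every other such action.

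\begin{cor}\label{univ}
A group that has a universal acylindrical action has a cobounded one on a quasi-tree. This applies to all hierarchically hyperbolic groups. In particular, the mapping class group of a closed orientable surface of genus at least $2$ acts acylindrically and coboundedly on a quasi-tree so that the loxodromic elements are exactly the pseudo-Anosov classes.
\end{cor}

For right-angled Artin groups, an action of this kind is provided by the extension graph of Kim and Koberda \cite{KK}. The actions we construct are usually far from being largest in the sense of \cite{ABO}, so there is no conflict with the examples in that paper of groups without a largest acylindrical action.

For hyperbolic groups we can also retain the metric by using several quasi-trees, and we determine exactly how many are needed.

\begin{thm}\label{hyp}
Let $G$ be an infinite hyperbolic group and let $n=\dim\partial G$. Then $G$ has generating sets $Y_0,\dots,Y_n$ such that:
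\begin{itemize}
\item[(a)] each $\Gamma(G,Y_k)$ is a quasi-tree on which $G$ acts acylindrically, with every element of infinite order loxodromic;
\item[(b)] the diagonal map $G\to\Gamma(G,Y_0)\times\dots\times\Gamma(G,Y_n)$ is a quasi-isometric embedding, and it is quasimedian (it preserves centers of triangles up to a bounded error).
\end{itemize}
No product of $n$ quasi-trees contains a quasi-isometrically embedded copy of $G$.
\end{thm}

Embeddings into $n+1$ trees with no equivariance are due to Buyalo and Lebedeva \cite{BL} and to Buyalo, Dranishnikov and Schroeder \cite{BDS}. A finitely generated group has \emph{property (QT)} if it acts on a finite product of quasi-trees with quasi-isometrically embedded orbits. Bestvina, Bromberg and Fujiwara \cite{BBF2} proved this for residually finite hyperbolic groups, with a number of factors that depends on the index of an auxiliary subgroup. Petyt, Spriano and Zalloum \cite{PSZ} showed that the quasimedian version, \emph{strong (QT)}, yields globally stable cylinders, and asked whether it holds without residual finiteness. A recent preprint \cite{OAI} constructs a hyperbolic group that is not residually finite. Theorem \ref{hyp} answers the question of \cite{PSZ}, and hence the question of Rips and Sela \cite{RS} on stable cylinders.

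\begin{cor}\label{cyl}
Every hyperbolic group has strong (QT) and admits globally stable cylinders.
\end{cor}

The proof of Theorem \ref{hyp} uses local finiteness. We do not obtain its analogue for other acylindrical actions, such as the action on a curve graph, for which an equivariant embedding into finitely many quasi-trees is given in \cite{PSZ}.

The quasi-tree of Theorem \ref{main} is obtained by coning off all geodesics that contain no high power. The closest precedent is due to Kapovich \cite{Kap}, who coned off a family of aperiodic words in a free group and used periodicity to prove acylindricity. The main new point is that coning off \emph{all} power-free geodesics turns any hyperbolic space with an acylindrical action into a quasi-tree. We prove this with a game reminiscent of Schmidt's \cite{Sch}, won by a weighting argument of Erd\H os--Selfridge type \cite{ES}. The stations of Section \ref{sechyp} are a coarse form of Krieger's markers \cite{Kri}, and their role is similar to that of the long thin covers of \cite{BLR}.

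\section{Preliminaries}

\subsection{Hyperbolic graphs}

Hyperbolic spaces are assumed to be geodesic. Given such a space $S$, take its points as vertices and join two of them when they are at distance at most $1$. The resulting graph has metric $\lceil \d\rceil$, so it is equivariantly quasi-isometric to $S$. Acylindricity and loxodromic elements are preserved by equivariant quasi-isometries. We may therefore work with an action of $G$ on a connected hyperbolic graph $(X,\d)$.

All points are vertices, all paths are edge paths, and paths are parametrized by intervals of integers. We write $\gamma[a,b]$ for a subpath and $[x,y]$ for a geodesic from $x$ to $y$. Let $(x|y)_p=\frac12(\d(p,x)+\d(p,y)-\d(x,y))$. Fix an integer $\delta\ge1$ such that, for all geodesics $\alpha,\beta$ from $p=\alpha(0)=\beta(0)$ to $x,y$ respectively, and for all $z$,
\begin{gather}
\d(\alpha(t),\beta(t))\le\delta\quad\text{for }0\le t\le (x|y)_p,\label{thin}\\
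(x|y)_p\ge\min\{(x|z)_p,(z|y)_p\}-\delta.\label{four}
\end{gather}
Whenever $\alpha(t)$ and $\beta(t)$ are defined, the triangle inequality gives
\begin{equation}\label{div}
\d(\alpha(t),\beta(t))\ge 2\big(t-(x|y)_p\big).
\end{equation}

\begin{lem}\label{shift}
Let $\gamma\colon[0,L]\to X$ be a geodesic from $x$ to $y$, let $g\in G$, and put $\tau=\d(x,gy)-L$. For each $s\in[0,L]$, one of the following holds:
\begin{itemize}
\item[(a)] $g\gamma(s)$ is within $2\delta$ of $[x,gx]$, and $s\le\d(x,gx)$;
\item[(b)] $g\gamma(s)$ is within $2\delta$ of $[y,gy]$;
\item[(c)] $s+\tau\in[0,L]$ and $\d(g\gamma(s),\gamma(s+\tau))\le2\delta$.
\end{itemize}
In particular, if $g$ moves both $x$ and $y$ by at most $e$, then $|\tau|\le e$ and (c) holds for all $s\in[e+3\delta,L-e-3\delta]$.
\end{lem}

\begin{proof}
Let $\beta\colon[0,L+\tau]\to X$ be a geodesic from $x$ to $gy$. If $s\le(x|gy)_{gx}$, then (a) holds by \eqref{thin}. Otherwise, applying \eqref{thin} at $gy$ shows that $g\gamma(s)$ is within $\delta$ of $\beta(s+\tau)$. The latter point is within $\delta$ of $\gamma(s+\tau)$ if $s+\tau\le(y|gy)_x$, and within $\delta$ of $[y,gy]$ if not. For the last statement, note that (b) forces $L-s\le\d(y,gy)+2\delta$.
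\end{proof}

\subsection{Coning off geodesics}

Two geodesics of the same length are \emph{$c$-parallel} if their corresponding points are at distance at most $c$.

\begin{defn}
A \emph{family of markers} is a $G$-invariant set $\M$ of geodesics of length at least $2$ that is closed under reversal. A geodesic is \emph{$\M$-free} if none of its subpaths is $2\delta$-parallel to a marker. The graph $X_\M$ has the same vertices as $X$, and two distinct vertices are adjacent if some $\M$-free geodesic joins them. Its metric is denoted by $\dm$.
\end{defn}

The group $G$ acts on $X_\M$. Edges of $X$ are $\M$-free, so $\dm\le\d$. Unless stated otherwise, ``geodesic'' refers to $X$.

\begin{lem}\label{count}
If a geodesic from $x$ to $y$ contains $m$ markers that are pairwise at distance at least $\delta$, then $\dm(x,y)\ge m$.
\end{lem}

\begin{proof}
Assume $m\ge2$, the other cases being trivial. Let the markers be $\gamma[a_j,b_j]$, where $\gamma(0)=x$ and $b_{j-1}+\delta\le a_j$. Put $\pi(w)=(w|y)_x$.

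We claim that $w,w'$ are not adjacent in $X_\M$ if $\pi(w)\le b_{j-1}$ and $\pi(w')\ge b_j$. Indeed, \eqref{four} gives $(w|w')_x\le\pi(w)+\delta\le a_j$. Let $\beta=[x,w']$. By \eqref{thin} at $x$, the segment $\beta[a_j,b_j]$ is $\delta$-parallel to $\gamma[a_j,b_j]$. By \eqref{thin} at $w'$, it is also $\delta$-parallel to a subpath of any geodesic from $w$ to $w'$. This proves the claim.

If $x=w_0,w_1,\dots$ is a path in $X_\M$, induction now gives $\pi(w_i)<b_{i+1}\le\pi(y)$ for $i<m$. Hence $w_i\ne y$ for $i<m$.
\end{proof}

\subsection{The bottleneck property}

We use Manning's criterion \cite[Theorem 4.6]{Man} in the form stated in \cite[Section 3]{BBFS}.

\begin{thm}\label{manning}
Suppose that, for some $\mu$, any two vertices of a connected graph are joined by a path that lies in the $\mu$-neighborhood of every path with the same endpoints. Then the graph is a quasi-tree.
\end{thm}

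\begin{defn}
A family $\M$ is \emph{avoidable} if there is $\mu_0$ with the following property. For every path $P$ in $X$ and every vertex $p$ on a geodesic between the endpoints of $P$, some $w\in P$ satisfies $\dm(p,w)\le\mu_0$.
\end{defn}

\begin{lem}\label{qt}
If $\M$ is avoidable, then $X_\M$ is a quasi-tree. Moreover, there is an integer $\mu$ such that every $p\in[x,y]$ is within $\dm$-distance $\mu$ of every path in $X_\M$ from $x$ to $y$. In particular,
\begin{equation}\label{add}
\dm(x,p)+\dm(p,y)\le\dm(x,y)+2\mu.
\end{equation}
\end{lem}

\begin{proof}
Replace each edge of the given path by an $\M$-free geodesic. Subpaths of $\M$-free geodesics are $\M$-free, so we obtain a path $P$ in $X$ within $\dm$-distance $1$ of the original one. Take an integer $\mu\ge\mu_0+1$ and apply Theorem \ref{manning}.
\end{proof}

\section{Proof of the main result}\label{secmain}

In this section $G$ acts acylindrically on $X$. Fix integers $R,B\ge1$ such that at most $B$ elements move each of two given points at distance at least $R$ by at most $20\delta$. Put $D=12\delta$, and fix an integer $\tau_*\ge D$ with
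$$B\sum_{\tau\ge\tau_*}(2/3)^\tau\le 1/4 .$$

\begin{defn}
A geodesic $\sigma$ has \emph{period} $\tau$ if there is $g\in G$ such that
$$\d(g\sigma(s),\sigma(s+\tau))\le4\delta$$
whenever $\sigma(s)$ and $\sigma(s+\tau)$ are defined. An \emph{$N$-power} is a geodesic of length $N\tau$ that has period $\tau$, for some $\tau\ge\tau_*$. The family of all $N$-powers is denoted by $\PN$.
\end{defn}

\subsection{Outline of the proof}

\noindent\textbf{Step 1:} We show that $\PN$ is avoidable for large $N$. Starting from $p$, we aim a geodesic at the path $P$. As $P$ is connected, we have two directions to choose from at every scale. A periodic geodesic determines its own continuation, and by acylindricity there are few such predictions for each period. We can therefore falsify each of them in time.

\medskip
\noindent\textbf{Step 2:} We show that if $\M\supseteq\PN$ is avoidable, then the action on $X_\M$ is acylindrical and has the same loxodromic elements as the action on $X$.

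\medskip
Both steps are stated in a form that can be used again in Section \ref{sechyp}.

\subsection{The game}\label{game}

Fix a path $P$, a vertex $p$ on a geodesic between its endpoints, and an integer $K\ge D$. In this subsection and the next, Gromov products are based at $p$, and $|z|=\d(p,z)$. For each $z\in P$, fix a geodesic $t\mapsto z(t)$ from $p=z(0)$ to $z$.

A \emph{position} is a pair $(z,t)$ with $z\in P$ and $0\le t\le|z|$. Put
$$P(z,t)=\{z\}\cup\{w\in P\mid (w|z)\ge t+\delta\}.$$
The position is \emph{terminal} if some $w\in P(z,t)$ has $|w|\le t+K$. From a non-terminal position one may \emph{move} to any $(z',t')$ with $z'\in P(z,t)$ and $t+\delta\le t'\le t+K$.

A \emph{play} starts at a position $(z_0,t_0)$ with $t_0=0$, and continues until it reaches a terminal position $(z_\omega,t_\omega)$. This happens after finitely many moves, because $P$ is finite. Choose $w\in P(z_\omega,t_\omega)$ with $|w|\le t_\omega+K$. The \emph{outcome} of the play is the geodesic $\gamma=w[0,t_\omega]$.

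We have $(w|z_\omega)\ge t_\omega$ and $(z_{i+1}|z_i)\ge t_i+\delta$. Downward induction using \eqref{four} gives $(w|z_i)\ge t_i$ for all $i$. Hence
\begin{equation}\label{lock}
\d(\gamma(s),z_i(s))\le\delta\qquad\text{for }0\le s\le t_i .
\end{equation}
If $\gamma$ is $\M$-free, then $\dm(p,w)\le K+1$. Thus \emph{to prove that $\M$ is avoidable, it suffices to produce a play with $\M$-free outcome, for some $K$ independent of $P$ and $p$.}

\begin{lem}\label{branch}
If $(z,t)$ is not terminal, then $P$ has a subpath $z=w_0,w_1,\dots,w_m$, traversed in either direction, that lies in $P(z,t)$ and satisfies $(w_m|z)<t+\delta+1$.
\end{lem}

\begin{proof}
The endpoints of $P$ have Gromov product $0$. By \eqref{four}, one of them has product at most $\delta$ with $z$. Walk along $P$ from $z$ towards this endpoint, and stop at the first vertex whose product with $z$ is less than $t+\delta+1$. The product starts at $|z|\ge t+\delta+1$ and changes by at most $1$ along an edge, so it stays at least $t+\delta$.
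\end{proof}

\subsection{Avoiding powers}\label{halving}

During a play we keep a finite list of \emph{threats}, which is initially empty. A threat is a pair $(g,\tau)$ together with a positive weight; the same pair may be listed more than once. A \emph{halving move} from a non-terminal position $(z,t)$ consists of three operations.
\begin{enumerate}
\item Add to the list, with weight $(2/3)^\tau$, every pair $(g,\tau)$ such that $\tau_*\le\tau\le t-R$ and
$$\d(gz(s-\tau),z(s))\le10\delta\quad\text{for } s=t-R\text{ and }s=t.$$
If $g$ and $h$ are both added with the same $\tau$, then $g^{-1}h$ moves $z(t-R-\tau)$ and $z(t-\tau)$ by at most $20\delta$. So at most $B$ pairs are added for each $\tau$, and the added weight is at most $1/4$.
\item Let $w_m$ be as in Lemma \ref{branch}. Say that a threat $(g,\tau)$ \emph{predicts} $v\in\{z,w_m\}$ if
$$\d\big(gz(t+D-\tau),v(t+D)\big)\le10\delta.$$
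By \eqref{div}, $\d(z(t+D),w_m(t+D))>2(D-\delta-1)\ge20\delta$, so no threat predicts both vertices. Choose $v$ so that the threats predicting it carry at most half of the total weight, and move to $(v,t+D)$.
\item Delete the threats that do not predict $v$, and multiply the remaining weights by $3/2$.
\end{enumerate}
Other moves leave the list unchanged. Since $(1+\frac14)\cdot\frac12\cdot\frac32<1$, the total weight is less than $1$ after every move.

\begin{prop}\label{powers}
Suppose that every interval of length $W$ in $[0,t_\omega]$ contains the interval $[t_i,t_{i+1}]$ of some halving move. Then the outcome is $\PN$-free for $N=W+R+1$.
\end{prop}

\begin{proof}
Suppose that $\gamma[a,a+N\tau]$ is $2\delta$-parallel to an $N$-power with period $\tau$. Then some $g\in G$ satisfies
\begin{equation}\label{per}
\d(g\gamma(s-\tau),\gamma(s))\le8\delta\qquad\text{for }a+\tau\le s\le a+N\tau.
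\end{equation}
The interval $[a+\tau+R,a+N\tau]$ has length at least $W\tau$, so it contains at least $\tau$ halving moves. By \eqref{lock} and \eqref{per}, the pair $(g,\tau)$ is added to the list at the first of them. At each of them we have $t_i+D-\tau\le t_i$ and $t_i+D=t_{i+1}$, so the same two inequalities show that $(g,\tau)$ predicts $z_{i+1}$. After $\tau$ halving moves this threat has weight $1$, which is impossible.
\end{proof}

\subsection{Loxodromic elements and acylindricity}

\begin{prop}\label{acyl}
Let $\M$ be an avoidable family that contains $\PN$ for some $N$. Then the action of $G$ on $X_\M$ is acylindrical, and it has the same loxodromic elements as the action on $X$.
\end{prop}

\begin{proof}
If a geodesic from $x$ to $y$ has a subpath of length $L$ and period $\tau\ge\tau_*$, then Lemma \ref{count} gives
\begin{equation}\label{lower}
\dm(x,y)\ge\Big\lfloor \frac{L}{(N+1)\tau}\Big\rfloor .
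\end{equation}

\emph{Loxodromic elements.} Since $\dm\le\d$, an element loxodromic on $X_\M$ is loxodromic on $X$. Conversely, let $g$ be loxodromic on $X$. Passing to a power, we may assume that $\lim\d(x,g^mx)/m>\tau_*$. Put $e=\d(x,gx)$. For infinitely many $m$, the number $\tau=\d(x,g^{m+1}x)-\d(x,g^mx)$ lies in $[\tau_*,e]$. For large such $m$, Lemma \ref{shift} shows that $[x,g^mx]$ has a subpath of period $\tau$ and length $\d(x,g^mx)-2e-6\delta$. By \eqref{lower}, $\lim\dm(x,g^mx)/m>0$.

\emph{Acylindricity.} Let $\e\ge1$ be an integer and let $\mu$ be as in Lemma \ref{qt}. Put $e=\e+2\mu+2\delta$ and $E=3e+R$. Suppose that $\dm(x,y)\ge4E$, and let $\mathcal G$ be the set of elements that move both $x$ and $y$ by at most $\e$ in $X_\M$. We will bound $|\mathcal G|$ independently of $x$ and $y$.

Let $\gamma=[x,y]$ and $f(s)=\dm(x,\gamma(s))$. By \eqref{add},
\begin{equation}\label{mono}
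f(s)+\dm(\gamma(s),\gamma(s'))\le f(s')+2\mu\qquad\text{for }s\le s'.
\end{equation}
In particular, $f(s')>f(s)+2\mu$ implies $s'>s$. Choose $a,t,b$ at which $f$ takes the values $E,2E,3E$. Then $a<t<b$ and $b-a\ge R$. For $s\in[a,b]$, the point $\gamma(s)$ is at $\dm$-distance at least $E-2\mu>e$ from both $x$ and $y$.

Let $g\in\mathcal G$. By \eqref{add}, the geodesics $[x,gx]$ and $[y,gy]$ lie within $\dm$-distance $\e+2\mu$ of $gx$ and $gy$ respectively. Hence alternatives (a) and (b) of Lemma \ref{shift} fail on $[a,b]$. So there is an integer $\tau(g)$ such that, for all $s\in[a,b]$,
\begin{equation}\label{slide}
\d\big(g\gamma(s),\gamma(s+\tau(g))\big)\le2\delta,\qquad\text{and consequently}\qquad |f(s+\tau(g))-f(s)|\le e .
\end{equation}
If $\tau(g)=\tau(h)$, then $g^{-1}h$ moves $\gamma(a)$ and $\gamma(b)$ by at most $4\delta$ in $X$. Therefore each value of $\tau(\cdot)$ is taken at most $B$ times.

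Now let $g_0,\dots,g_m\in\mathcal G$, with $m\ge1$, be such that the numbers $\tau_i=\tau(g_i)$ satisfy $\tau_{i+1}-\tau_i\ge\tau_*$. Let $\tau=\tau_{j+1}-\tau_j$ be the smallest of these differences. By \eqref{slide}, the element $g_{j+1}g_j^{-1}$ shows that $\gamma[a+\tau_j,b+\tau_{j+1}]$ has period $\tau$. Since $E-2e>2\mu$, comparing values of $f$ gives
$$a+\tau_j<t+\tau_0<t+\tau_m<b+\tau_{j+1}.$$
Thus $\gamma[t+\tau_0,t+\tau_m]$ has period $\tau$ and length at least $m\tau$. By \eqref{mono} and \eqref{slide}, its endpoints are at $\dm$-distance at most $2e+2\mu\le3e$. Hence $m<(N+1)(3e+1)$ by \eqref{lower}. It follows that $|\mathcal G|\le B\tau_*(N+1)(3e+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $X$ be the graph associated with $S$. Put $N=2D+R+1$ and $\M=\PN$. Play the game with $K=D$, using only halving moves. Proposition \ref{powers} applies with $W=2D$, so $\M$ is avoidable. By Lemma \ref{qt} and Proposition \ref{acyl}, $X_\M$ is a quasi-tree, and the action on it is acylindrical with the required loxodromic elements.

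We next show that this action is cobounded. Let $\gamma$ be a shortest geodesic from an arbitrary vertex to the orbit $Go$. The function $\d(\cdot,Go)$ is $G$-invariant and $1$-Lipschitz, and it decreases at unit speed along $\gamma$. Hence $\d(g\gamma(s-\tau),\gamma(s))\ge\tau$ for all $g$, $s$ and $\tau$. Since $\tau_*>8\delta$, inequality \eqref{per} cannot hold, and $\gamma$ is $\M$-free. So every vertex of $X_\M$ is within distance $1$ of $Go$.

Put $Y=\{g\ne1\mid\dm(o,go)\le3\}$. Approximating the vertices of a path from $o$ to $go$ by orbit points shows that $Y$ generates $G$ and that
$$\tfrac13\dm(o,go)\le|g|_Y\le\max\{1,\dm(o,go)\}.$$
Thus the orbit map is an equivariant quasi-isometry from $\Gamma(G,Y)$ to $X_\M$. This gives (a) and (b), and (c) follows because $\dm$ is bounded by the metric of $X$. \qed

\section{Hyperbolic groups}\label{sechyp}

Let $G$ be an infinite hyperbolic group and let $n=\dim\partial G$. If $n=0$, then $G$ is virtually free and a finite generating set satisfies Theorem \ref{hyp}. We therefore assume $n\ge1$. Let $X$ be the Cayley graph of $G$ with respect to a finite symmetric generating set $\mathcal A\not\ni1$, and let $V(r)$ be the number of vertices in a closed ball of radius $r$. The action on $X$ is acylindrical, and we keep the constants $R,B,D,\tau_*$ of Section \ref{secmain}.

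\subsection{Outline of the proof}

We need $n+1$ avoidable families, each containing $\PN$, such that every sufficiently long geodesic (of a preferred kind) contains a marker from one of them.

\medskip
\noindent\textbf{Step 1:} We construct maps to $\mathbb R^n$ that cannot be almost constant along a long path in a sphere of $X$.

\medskip
\noindent\textbf{Step 2:} We select an invariant family of segments, called stations, which occur along every long power-free preferred geodesic, but only sparsely.

\medskip
\noindent\textbf{Step 3:} We evaluate the maps of Step 1 at points on both sides of a station, add the two values, and give the sum one of $n+1$ colors. A player who has passed the station knows one summand and controls the other. The player can therefore avoid a prescribed color, in whichever direction the station is crossed.

\subsection{Maps on spheres}

An \emph{$r$-chain} is a sequence whose consecutive terms are at distance at most $r$. Recall that $\asdim Z\le n$ if, for every $r$, the space $Z$ is a union of $n+1$ sets in each of which the $r$-chains have uniformly bounded diameter. We need two results from dimension theory.

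\begin{thm}[Buyalo--Lebedeva \cite{BL}]\label{BLthm}
We have $\asdim G=n+1$. Moreover, for a visual metric on $\partial G$, there is $\kappa>0$ such that, for all small $s>0$, the space $\partial G$ is covered by $n+1$ families of sets of diameter at most $s$, where distinct sets of one family are at distance at least $\kappa s$.
\end{thm}

The second statement says that the capacity dimension of $\partial G$ is $n$. It follows from the formulation in \cite{BL} by shrinking the sets of a colored cover by half of its Lebesgue number.

\begin{thm}[Kasprowski {\cite[Theorem 1.1]{Kas}}]\label{Kasthm}
If a finite group $F$ acts isometrically on a proper metric space $Z$, then $\asdim F\backslash Z=\asdim Z$.
\end{thm}

\begin{lem}\label{maps}
Given $c,\eta>0$, there are an integer $q$ and maps $\phi_{O,\ell}\colon G\to\mathbb R^n$, indexed by the nonempty sets $O\subset G$ of diameter at most $c$ and the integers $\ell\ge0$, such that:
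\begin{itemize}
\item[(a)] $\phi_{gO,\ell}(gu)=\phi_{O,\ell}(u)$ for all $g,u\in G$;
\item[(b)] each coordinate of $\phi_{O,\ell}$ is $\eta$-Lipschitz;
\item[(c)] if $u_0,\dots,u_m$ is a $\delta$-chain with $\d(u_0,u_m)\ge q$ and $|\d(u_i,O)-\ell|\le c+4\delta$ for all $i$, then some coordinate of $\phi_{O,\ell}$ takes two values on the chain that differ by at least $1$.
\end{itemize}
\end{lem}

\begin{proof}
There are finitely many orbits of sets $O$. So it suffices to fix $O$ and to construct maps satisfying (b) and (c) that are invariant under its finite stabilizer $F$. Put
$$U_\ell=\{u\in G:\ |\d(u,O)-\ell|\le c+4\delta\},\qquad Z=\bigcup_{\ell\ge0}U_\ell\times\{\ell^2\}\subset G\times\mathbb R .$$
With the sum metric, $Z$ is a proper space on which $F$ acts isometrically.

We claim that $\asdim Z\le n$. Fix $o\in O$ and a visual metric $\varrho$ comparable to $\exp(-\alpha(\cdot|\cdot)_o)$. Every $u\in G$ lies uniformly close to a geodesic ray from $o$; call its endpoint $\xi_u$. For $u,u'\in U_\ell$, the distance $\d(u,u')$ equals $2\max\{0,\ell-(\xi_u|\xi_{u'})_o\}$ up to an additive error independent of $\ell$. Hence, given $r$, there is $C$ such that $\d(u,u')\le r$ implies $\varrho(\xi_u,\xi_{u'})\le C\exp(-\alpha\ell)$. For large $\ell$, apply Theorem \ref{BLthm} with $s=2C\kappa^{-1}\exp(-\alpha\ell)$, and pull the $n+1$ families back by $u\mapsto\xi_u$. This covers $U_\ell$ by $n+1$ sets. An $r$-chain in one of them maps to a set of diameter at most $s$, so its diameter is bounded independently of $\ell$. Each level of $Z$ with $\ell>r$ is farther than $r$ from all other levels, and finitely many levels form a bounded set. The claim follows.

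Apply Theorem \ref{Kasthm} and take $r=\delta+2/\eta$. Pulling back a cover of $F\backslash Z$, we obtain $F$-invariant sets $Z_0,\dots,Z_n$ covering $Z$. An $r$-chain in $Z_i$ lies in a union of $|F|$ balls of uniformly bounded radius, so its diameter is at most some constant $r'$. Let $U_{\ell,i}\subset U_\ell$ be the part of $Z_i$ at level $\ell$. For $1\le i\le n$, define the $i$-th coordinate of $\phi_{O,\ell}(u)$ to be $\eta\,\d(u,U_{\ell,i})$, or $0$ if $U_{\ell,i}$ is empty.

Suppose that every coordinate varies by less than $1$ on a $\delta$-chain in $U_\ell$. If the chain meets $U_{\ell,i}$ for some $i\ge1$, then it stays within $1/\eta$ of $U_{\ell,i}$, and nearest points in $U_{\ell,i}$ form an $r$-chain. Otherwise the chain lies in $U_{\ell,0}$. In both cases its diameter is at most $r'+2/\eta$. Any larger $q$ satisfies (c).
\end{proof}

\subsection{Choosing the constants}

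The constants are chosen in the following order.
\begin{itemize}
\item Put $c=\tau_*+2\delta$, and choose $\eta>0$ with $\eta(2c+19\delta)<\frac1{2(n+1)}$. Take $q\ge2\delta+2$ and maps $\phi_{O,\ell}$ from Lemma \ref{maps}.
\item Put $K=q+D$, $H=K+8\delta$, $M=2V(4\delta)^4$ and $J=(n+1)(M+1)$.
\item Join distinct $g,g'\in G$ if $g'=ugv$ with $|u|,|v|\le H$. This graph has bounded degree, so it has a proper coloring $\chi\colon G\to I$ with $I$ finite.
\item Assign distinct positive integers $\nu(a,\zeta,j)$ to the triples in $I\times\{\pm1\}\times\{1,\dots,J\}$, and put $\Delta(a,\zeta,j)=3K\cdot2^{\nu(a,\zeta,j)}$.
\item Choose an integer $T\ge K+\max\Delta$ with $T>K(MJ+2)$, and put $N=T+R+1$.
\item Put $\lambda=N\max\{T\tau_*,(V(c)+1)H\}$ and $\Lambda=\lambda+2T$.
\end{itemize}

\subsection{Stations}

Order $\mathcal A$. A path is \emph{normal} if its label is the lexicographically least geodesic word representing the corresponding element. There is exactly one normal path from any vertex to any other, and subpaths and translates of normal paths are normal. The \emph{word at $s$} of a path $\gamma$ is the label of $\gamma[s-\lambda,s+\lambda]$.

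\begin{defn}
A \emph{station} is a normal path $\rho\colon[-\Lambda,\Lambda]\to X$ that contains no $N$-power and whose word at $0$ is lexicographically strictly smaller than its word at $s$ whenever $0<|s|\le2T$. Its \emph{index} is $\chi(\rho(-\Lambda)^{-1}\rho(\Lambda))$.

A \emph{sighting with error $e$} on a geodesic $\gamma$ is a triple $(\rho,\zeta,s)$, where $\rho$ is a station and $\zeta=\pm1$, such that $\gamma(s+\zeta u)$ is defined and within $e$ of $\rho(u)$ for all $|u|\le\Lambda$.
\end{defn}

\begin{lem}\label{sparse}
For every geodesic $\gamma$ and every $s_0$, there are at most $M$ sightings $(\rho,\zeta,s)$ on $\gamma$ with error $4\delta$ and $|s-s_0|\le T$.
\end{lem}

\begin{proof}
By symmetry it suffices to bound the number with $\zeta=1$ by $V(4\delta)^4$. Each such sighting gives a normal path $\beta(u)=\rho(u-s)$, defined for $|u-s_0|\le\lambda+T$. Its endpoints are within $4\delta$ of $\gamma(s_0\pm(\lambda+T))$, so there are at most $V(4\delta)^2$ possibilities for $\beta$. The path $\beta$ determines $s$, because $s$ is the unique point of $[s_0-T,s_0+T]$ at which the word of $\beta$ is least. Given $s$, there are at most $V(4\delta)^2$ possibilities for the endpoints of $\rho$, and these determine $\rho$.
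\end{proof}

The next lemma takes care of torsion.

\begin{lem}\label{center}
One can assign $G$-equivariantly to each station $\rho$ a set $O_\rho\ni\rho(0)$ of diameter at most $c$ so that the following holds. If $\rho,\rho'$ have the same index and their corresponding endpoints are at distance at most $H$, then $O_\rho=O_{\rho'}$.
\end{lem}

\begin{proof}
Let $Q$ be the set of elements that move each endpoint of $\rho$ by at most $H$. It is symmetric and contains $1$. Put $O_\rho=\langle Q\rangle\rho(0)$. This assignment is equivariant.

An element $g\in Q^{V(c)+1}$ moves the endpoints of $\rho$ by at most $e=(V(c)+1)H$. Let $\tau$ be as in Lemma \ref{shift}, so $|\tau|\le e$. If $|\tau|\ge\tau_*$, then $\rho$ has a subpath of period $|\tau|$ and length $2\Lambda-2e-6\delta\ge Ne$. This subpath contains an $N$-power, which is excluded. Hence $|\tau|<\tau_*$, and $g$ moves $\rho(0)$ by at most $c$. As $G$ acts freely on vertices, $|Q^{V(c)+1}|\le V(c)$. The increasing sequence $Q\subseteq Q^2\subseteq\dots\subseteq Q^{V(c)+1}$ therefore has two equal consecutive terms. So $\langle Q\rangle=Q^{V(c)+1}$, and $O_\rho$ has diameter at most $c$.

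For $\rho'$ as in the statement, the choice of $\chi$ gives $\rho(-\Lambda)^{-1}\rho(\Lambda)=\rho'(-\Lambda)^{-1}\rho'(\Lambda)$. Both paths are normal, so $\rho'=g\rho$ for some $g$, and $g\in Q$. Thus $O_{\rho'}=gO_\rho=O_\rho$.
\end{proof}

\subsection{Choosing the markers}

For $k\in\{0,\dots,n\}$, say that a point of $\mathbb R^n$ has \emph{color $k$} if all its coordinates are at distance at least $\frac1{2(n+1)}$ from $\mathbb Z+\frac k{n+1}$. Each coordinate rules out at most one $k$, so every point has at least one color.

For a station $\rho$ of index $a$, put $\ell_\rho(\zeta,j)=\Lambda+\Delta(a,\zeta,j)$. An \emph{extension} of $\rho$ is a geodesic $\sigma\colon[-\Lambda-T,\Lambda+T]\to X$ that restricts to $\rho$. For $1\le j\le J$, its \emph{$j$-th reading} is
$$\sum_{\zeta=\pm1}\phi_{O_\rho,\ell_\rho(\zeta,j)}\Big(\sigma\big(\zeta\,\ell_\rho(\zeta,j)\big)\Big)\in\mathbb R^n .$$
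Translates of $\sigma$ have the same readings. Let $\M_k$ consist of the $N$-powers, the extensions of stations with more than $M$ readings of color $k$, and the reverses of these extensions. Since $J=(n+1)(M+1)$, every extension of a station belongs to some $\M_k$.

\begin{lem}\label{cover}
There is $L$ such that every normal path of length $L$ contains a marker from one of $\M_0,\dots,\M_n$.
\end{lem}

\begin{proof}
Take $L=2(2T|\mathcal A|^{2\lambda}+\Lambda+T)$, and let $\gamma$ be a normal path of length $L$ that contains no $N$-power. Suppose that its words at $s$ and $s+\tau$ coincide, where $0<\tau\le2T$. Then some $g$ satisfies $g\gamma(u)=\gamma(u+\tau)$ for $|u-s|\le\lambda$. The element $g^{\tau_*}$ shows that $\gamma[s-\lambda,s+\lambda]$ has period $\tau\tau_*$. As $2\lambda\ge N\tau\tau_*$, this gives an $N$-power, a contradiction.

Start at the midpoint of $\gamma$ and, as long as possible, jump by at most $2T$ to a parameter with a smaller word. There are fewer than $|\mathcal A|^{2\lambda}$ jumps. We stop at the center of a station, at distance at least $\Lambda+T$ from both ends of $\gamma$. Hence $\gamma$ contains an extension of a station.
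\end{proof}

\begin{prop}\label{colors}
Each family $\M_k$ is avoidable.
\end{prop}

\begin{proof}
We play the game of Section \ref{game} with $K=q+D$.

\emph{The strategy.} A \emph{task} at a non-terminal position $(z,t)$ consists of a sighting $(\rho,\zeta,s)$ on $z[0,t]$ with error $3\delta$ and a number $j\in\{1,\dots,J\}$, such that $s\ge\ell^-$. Here we write
$$O=O_\rho,\qquad\ell^+=\ell_\rho(\zeta,j),\qquad\ell^-=\ell_\rho(-\zeta,j).$$
The \emph{time} of the task is $\theta=s+\ell^+$, and the task is \emph{due} if $t+q\le\theta<t+q+D$. If no task is due, we make a halving move. Otherwise we pick any due task and \emph{perform} it as follows.

Let $w_0,\dots,w_m$ be given by Lemma \ref{branch}. The position is not terminal, so $|w_i|>t+K>\theta$, and we can put $u_i=w_i(\theta)$. Since $(w_i|w_{i+1})\ge|w_i|-1\ge\theta$, these points form a $\delta$-chain. By \eqref{div}, $\d(u_0,u_m)\ge2(q-\delta-1)\ge q$. Also $w_i(s)$ is within $\delta$ of $z(s)$, and hence within $4\delta$ of $\rho(0)$. This gives $|\d(u_i,O)-\ell^+|\le c+4\delta$. By Lemma \ref{maps}, some coordinate of
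$$\phi_{O,\ell^+}(u_i)+\phi_{O,\ell^-}(z(s-\ell^-))$$
varies by at least $1$ as $i$ varies, in steps of at most $\eta\delta$. So it is within $\eta\delta$ of $\mathbb Z+\frac k{n+1}$ for some $i$. We move to $(w_i,\theta)$.

Let $\gamma$ be the outcome. By \eqref{lock}, every performed task comes from a sighting on $\gamma$ with error $4\delta$, and
\begin{equation}\label{done}
\begin{gathered}
\text{some coordinate of }\ \phi_{O,\ell^+}(\gamma(s+\ell^+))+\phi_{O,\ell^-}(\gamma(s-\ell^-))\\
\text{is within $3\eta\delta$ of }\mathbb Z+\tfrac k{n+1}.
\end{gathered}
\end{equation}

\emph{The outcome is $\PN$-free.} An interval $[b,b+T]\subset[0,t_\omega]$ contains at least $T/K-2>MJ$ moves. Those that perform tasks end at distinct times $\theta\in[b,b+T]$, and the corresponding sightings satisfy $|s-(b-\Lambda)|\le T$. By Lemma \ref{sparse}, there are at most $MJ$ such moves. So the interval contains a halving move, and Proposition \ref{powers} applies with $W=T$.

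\emph{The outcome is $\M_k$-free.} Let $\sigma$ be an extension of a station $\rho$ of index $a$. Suppose that, for some $s$ and $\zeta$,
$$\d(\gamma(s+\zeta u),\sigma(u))\le2\delta\qquad\text{for all }|u|\le\Lambda+T.$$
We must show that at most $M$ readings of $\sigma$ have color $k$.

Fix $j$, and put $\theta=s+\Lambda+\Delta(a,\zeta,j)\le t_\omega$. Let $i$ be the largest number with $t_i+q\le\theta$. Then $i<\omega$ and $\theta<t_{i+1}+q$, so $t_i>\theta-2K\ge s+\Lambda$. By \eqref{lock}, the sighting $(\rho,\zeta,s)$ and the number $j$ form a task at $(z_i,t_i)$. If the next move were a halving move, then $t_{i+1}=t_i+D$ and this task would have been due, contrary to the strategy. So that move performs a task, given by some $(\rho',\zeta',s')$ and $j'$. Its time $t_{i+1}$ is within $K$ of $\theta$. If $a'$ is the index of $\rho'$, this says that
\begin{equation}\label{clash}
\big|\Delta(a,\zeta,j)-\Delta(a',\zeta',j')-(s'-s)\big|\le K .
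\end{equation}
\begin{itemize}
\item[Case 1:] $(a',\zeta',j')=(a,\zeta,j)$. Then $|s-s'|\le K$, so corresponding endpoints of $\rho$ and $\rho'$ are at distance at most $H$. By Lemma \ref{center}, $O_\rho=O_{\rho'}$. Hence the two tasks have the same $O,\ell^+,\ell^-$, and $|s-s'|=\d(\gamma(s),\gamma(s'))\le c+6\delta$. The points $\sigma(\zeta\ell^+)$ and $\sigma(-\zeta\ell^-)$ are therefore within $c+8\delta$ of $\gamma(s'+\ell^+)$ and $\gamma(s'-\ell^-)$ respectively. By \eqref{done} for the performed task, some coordinate of the $j$-th reading of $\sigma$ is within $\eta(2c+19\delta)<\frac1{2(n+1)}$ of $\mathbb Z+\frac k{n+1}$. This reading does not have color $k$.

\item[Case 2:] $(a',\zeta',j')\ne(a,\zeta,j)$. By \eqref{clash}, $|s-s'|\le T$, so Lemma \ref{sparse} leaves at most $M$ possibilities for $(\rho',\zeta',s')$. Each of them arises in this case for at most one $j$. Indeed, the difference $\Delta(a,\zeta,j)-\Delta(a',\zeta',j')=3K(2^\nu-2^{\nu'})$ is a multiple of $3K$, so \eqref{clash} determines it. A nonzero number of the form $2^\nu-2^{\nu'}$ determines $\nu$, and $\nu$ determines $j$.
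\end{itemize}
Thus Case 2 occurs for at most $M$ values of $j$, and only these readings can have color $k$.
\end{proof}

\subsection{Proof of Theorem \ref{hyp}}

The graph $X_{\M_k}$ is the Cayley graph of $G$ with respect to the set $Y_k$ of neighbors of $1$. Part (a) follows from Proposition \ref{colors}, Lemma \ref{qt} and Proposition \ref{acyl}, since elements of infinite order are loxodromic on $X$.

By Lemma \ref{cover}, the normal path from $1$ to $g$ contains $\lfloor|g|_{\mathcal A}/(L+\delta)\rfloor$ markers from $\M_0\cup\dots\cup\M_n$ that are pairwise at distance at least $\delta$. Applying Lemma \ref{count} to each family gives
$$\Big\lfloor\frac{|g|_{\mathcal A}}{L+\delta}\Big\rfloor\le\sum_{k=0}^n|g|_{Y_k}\le(n+1)|g|_{\mathcal A}.$$
So the diagonal map is a quasi-isometric embedding. A center of a geodesic triangle in $X$ is uniformly close to all three sides. By Lemma \ref{qt}, it is uniformly close in $X_{\M_k}$ to all three sides of any $X_{\M_k}$-geodesic triangle with the same vertices. Hence it is uniformly close to the centers of that triangle. This proves (b).

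Finally, a product of $n$ quasi-trees has asymptotic dimension at most $n$, while $\asdim G=n+1$ by Theorem \ref{BLthm}. \qed

\subsection{Applications of Theorems \ref{main} and \ref{hyp}}

\begin{proof}[Proof of Corollary \ref{univ}]
Apply Theorem \ref{main} to a universal acylindrical action. Hierarchically hyperbolic groups have such actions by \cite{ABD}. The action of the mapping class group on the curve graph is acylindrical \cite{Bow}, the curve graph is hyperbolic, and the loxodromic elements are exactly the pseudo-Anosov classes \cite{MM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cyl}]
The statement is trivial for finite groups. For infinite hyperbolic groups, Theorem \ref{hyp}(b) provides an equivariant quasimedian quasi-isometric embedding into a finite product of quasi-trees, which is strong (QT). By \cite[Theorem 5.8]{PSZ}, a hyperbolic space with such an embedding admits invariant globally stable cylinders.
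\end{proof}

\end{document}
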